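\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rd}{\bR^d}
\newcommand{\rdd}{\bR^{2d}}
\newcommand{\rn}{\bR^n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\begin{abstract}
We estimate how much of the energy of a metaplectic Wigner distribution $W_\cA(f,g)$ can lie in a set of given measure. If $W_\cA$ is shift-invertible, then for all $f,g\in L^2(\rd)$ and every $\Omega\subset\rdd$, a fraction at least $\exp(-C_d(|\Omega|/|\det E_\cA|)^{1/d})$ of the energy lies outside $\Omega$. The power $1/d$ is optimal, and without shift-invertibility there is no positive bound in terms of $|\Omega|$. In particular, Benedicks' theorem for the short-time Fourier transform holds with the optimal exponent for arbitrary windows and sets, in every dimension.

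We also prove Nazarov's inequality on $\rn$, $n\geq2$, with constant $C\exp(C(|S||\Sigma|)^{1/2})$. For $n=2$ this is its conjectured optimal form. For general $n$ we obtain the conjectured power $1/n$ when one of the two sets has a small sumset.
\end{abstract}

\title[Uncertainty for metaplectic Wigner distributions]{Optimal Uncertainty Exponents for Metaplectic Wigner Distributions and Nazarov's Inequality in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{42B10, 42B35, 42C15, 11B30}
\keywords{Uncertainty principle, Nazarov's inequality, short-time Fourier transform, metaplectic Wigner distributions, modulation spaces, sumsets}
\maketitle

\section{Introduction}

By the theorems of Benedicks \cite{Ben} and of Amrein and Berthier \cite{AB}, a non-zero function and its Fourier transform cannot both be supported on sets of finite measure. Nazarov \cite{Naz} found the quantitative form of this principle on the line: for $S,\Sigma\subset\bR$ of finite measure,
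\begin{equation}\label{nazintro}
\norm{f}_2\leq Ce^{C|S||\Sigma|}\big(\norm{f}_{L^2(S^c)}+\norm{\hat f}_{L^2(\Sigma^c)}\big),\qquad f\in L^2(\bR).
\end{equation}
Jaming \cite{Jam07} extended \eqref{nazintro} to $\rn$ with the same exponent $|S||\Sigma|$, and with an alternative exponent involving the mean width of one of the sets. Gaussians and balls only require the exponent $(|S||\Sigma|)^{1/n}$, which is conjectured to suffice for all sets, cf. \cite{Jam07}.

In time-frequency analysis the pair $(f,\hat f)$ is replaced by a single function on phase space, such as the \emph{short-time Fourier transform} (STFT)
\[
V_gf(x,\xi)=\int_{\rd}f(t)\overline{g(t-x)}e^{-2\pi i\xi\cdot t}dt,\qquad (x,\xi)\in\rdd.
\]
Jaming \cite{Jam98}, Janssen \cite{Jan} and Wilczok \cite{Wil} proved that $V_gf$ has support of infinite measure unless $f=0$ or $g=0$. Quantitative versions were studied by Demange \cite{Dem} and by Fern\'andez and Galbis \cite{FG}. The basic problem is to determine how small the energy of $V_gf$ outside a set $\Omega$ can be, given only $|\Omega|$.

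For the Gaussian window the answer is the Faber--Krahn inequality of Nicola and Tilli \cite{NT}. Balls are optimal, and the energy left outside is $\exp(-(1+o(1))(d!\,|\Omega|)^{1/d})$ as $|\Omega|\to\infty$. Their proof depends on the analyticity of the Bargmann transform. For general windows one can combine the argument of \cite{Jam98,Jan} with the inequality of \cite{Jam07} on $\rdd$, but in terms of the measure alone this gives only $\exp(-C|\Omega|^2)$.

The same problem can be posed for every \emph{metaplectic Wigner distribution}
\[
W_\cA(f,g)=\hat\cA(f\otimes\bar g),\qquad \hat\cA\in Mp(2d,\bR).
\]
Cordero and Giacchi \cite{CG} asked which of these representations measure the local time-frequency content of a signal. They showed that the \emph{shift-invertible} ones, for which a certain submatrix $E_\cA$ of $\cA$ is invertible, are rescaled STFTs up to chirps and characterize modulation spaces. Gr\"ochenig and Shafkulovska \cite{GS} determined the distributions that obey the qualitative theorem of Benedicks.

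Our main result (Theorems \ref{thmSTFT} and \ref{thmWA} below) gives the correct order in the exponent for all of these distributions, in every dimension.

\medskip
\noindent\emph{If $W_\cA$ is shift-invertible, then for all $f,g\in L^2(\rd)$ and all $\Omega\subset\rdd$ of finite measure,}
\begin{equation}\label{mainintro}
\int_{\Omega^c}|W_\cA(f,g)(z)|^2dz\geq \exp\Big(-C_d\Big(\frac{|\Omega|}{|\det E_\cA|}\Big)^{1/d}\Big)\norm{f}_2^2\norm{g}_2^2,
\end{equation}
\emph{and the power $1/d$ cannot be lowered. If $W_\cA$ is not shift-invertible, no positive lower bound depending only on $\cA$ and $|\Omega|>0$ exists.}

\medskip
Thus, up to the constant in the exponent, no choice of window, signal and set does better than Gaussians on a ball. To our knowledge, \eqref{mainintro} is new even for the STFT with $d=1$. Our second result (Theorem \ref{thmPlane}) concerns the Fourier transform itself.

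\medskip
\noindent\emph{For $n\geq2$, all $S,\Sigma\subset\rn$ of finite measure and all $f\in L^2(\rn)$,}
\begin{equation}\label{planeintro}
\norm{f}_2\leq C_ne^{C_n(|S||\Sigma|)^{1/2}}\big(\norm{f}_{L^2(S^c)}+\norm{\hat f}_{L^2(\Sigma^c)}\big).
\end{equation}
\emph{In particular, the conjectured form of Nazarov's inequality holds in the plane.}

\medskip
For $n\geq3$ and arbitrary sets we do not reach the power $1/n$. We obtain it up to a logarithmic factor measuring the additive growth of $S$ (Theorem \ref{thmSum}), and this is enough for \eqref{mainintro}. We do not optimize the constants.

The proofs have two parts. In the first, we apply \eqref{nazintro} alternately to the rows and the columns of a partial Fourier transform of $f$. This is an analytic counterpart of the induction used by Meshulam \cite{Mes} for exact supports in finite abelian groups. For approximate supports the argument must be repeated for every dyadic size of the sections of $S$, and the work lies in controlling the repetitions.

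The second part is specific to phase space. We use the observation of \cite{Jam98,Jan} that the product of an ambiguity function with its reflection is Fourier invariant. By letting the centre of reflection vary, we show that if $V_gf$ were too concentrated, its level sets would have small sumsets. A bootstrap based on the Pl\"unnecke--Ruzsa inequality then removes the logarithmic factor.

\medskip
{\bf Outline.} Section \ref{sec:prel} fixes the notation and states the results we quote. Section \ref{sec:plane} proves \eqref{planeintro}, and Section \ref{sec:sum} treats sets with small sumsets. The estimate for the STFT is proved in Section \ref{sec:stft}, and the dichotomy for metaplectic Wigner distributions in Section \ref{sec:meta}. Section \ref{sec:appl} gives applications to modulation spaces and to Lieb's inequality in the quasi-Banach range. The Appendix transfers the Pl\"unnecke--Ruzsa inequality to compact sets.

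\section{Preliminaries}\label{sec:prel}

\textbf{Notation.} All sets are Borel sets, $|E|$ is the Lebesgue measure of $E$, and $\norm{h}_E:=\norm{h}_{L^2(E)}$. The inner product is conjugate-linear in its second argument. Unless otherwise stated, the positive constants $c,C$ and those implied by $\lesssim$ depend only on the dimension. They may change from line to line.

\subsection{Fourier transform}
We use $\hat f(\xi)=\int f(x)e^{-2\pi i\xi\cdot x}dx$ and set
\[
\eps(f;S,\Sigma):=\norm{f}_{S^c}+\norm{\hat f}_{\Sigma^c}.
\]
Nazarov's theorem will be used in the following form, which is equivalent to \eqref{nazintro}.

\begin{theorem}[\cite{Naz}]\label{thmNaz}
For all $S,\Sigma\subset\bR$ of finite measure and all $f\in L^2(\bR)$,
\[
\norm{f}_2\leq e^{C(1+|S||\Sigma|)}\eps(f;S,\Sigma).
\]
\end{theorem}

For small sets there is a standard elementary estimate, cf. \cite{DS}.

\begin{lemma}\label{lemSmall}
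If $E,F\subset\bR^m$ have finite measure, $|E||F|\leq 1/16$, and $u\in L^2(\bR^m)$, then
\[
\norm{\hat u}_F\leq\tfrac13\norm{\hat u}_{F^c}+\tfrac43\norm{u}_{E^c}.
\]
The same holds for the inverse Fourier transform.
\end{lemma}
\begin{proof}
The Fourier transform of $1_Eu$ is bounded by $|E|^{1/2}\norm{u}_2$. Hence
\[
\norm{\hat u}_F\leq\tfrac14\norm{u}_2+\norm{u}_{E^c}\leq\tfrac14\norm{\hat u}_F+\tfrac14\norm{\hat u}_{F^c}+\norm{u}_{E^c}.\qedhere
\]
\end{proof}

For $n\geq2$ we write $x=(x_1,x')$ and $\xi=(\xi_1,\xi')$ in $\bR\times\bR^{n-1}$. The sections of $S,\Sigma\subset\rn$ that we need are
\[
S_{x_1}=\{x':(x_1,x')\in S\}\subset\bR^{n-1},\qquad \Sigma^{\xi'}=\{\xi_1:(\xi_1,\xi')\in\Sigma\}\subset\bR.
\]
Given $f\in L^2(\rn)$, we denote by $G(x_1,\xi')$ its partial Fourier transform in $x'$. Then $\norm{G}_2=\norm{f}_2$. For a.e.\ $x_1$, the \emph{row} $G(x_1,\cdot)$ is the Fourier transform of $f(x_1,\cdot)$. For a.e.\ $\xi'$, the \emph{column} $G(\cdot,\xi')$ has Fourier transform $\hat f(\cdot,\xi')$.

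\subsection{Time-frequency analysis tools}
We refer to \cite{Gro} for this subsection. For $z=(x,\xi)$ and $w=(y,\eta)$ in $\rdd$, put
\[
\rho(z)g(t)=e^{-\pi ix\cdot\xi}e^{2\pi i\xi\cdot t}g(t-x),\qquad [z,w]=\xi\cdot y-x\cdot\eta=-z\cdot Jw,
\]
where $J(y,\eta)=(\eta,-y)$. Then $\rho(z)^*=\rho(-z)$ and
\begin{equation}\label{comm}
\rho(z)\rho(w)=e^{\pi i[z,w]}\rho(z+w).
\end{equation}
The \emph{ambiguity function} of $f,g\in L^2(\rd)$ is $A(f,g)(z)=\la f,\rho(z)g\ra$. It is continuous and vanishes at infinity, and $|A(f,g)|=|V_gf|\leq\norm{f}_2\norm{g}_2$. Moyal's identity reads
\begin{equation}\label{moyal}
\la A(f_1,g_1),A(f_2,g_2)\ra=\la f_1,f_2\ra\overline{\la g_1,g_2\ra}.
\end{equation}
For $\varphi(t)=2^{d/4}e^{-\pi|t|^2}$ we have $A(\varphi,\varphi)(z)=e^{-\pi|z|^2/2}$.

For $0<p\leq\infty$, the \emph{modulation space} $M^p(\rd)$ consists of those $f\in\cS'(\rd)$ for which $\norm{f}_{M^p}=\norm{V_\varphi f}_p$ is finite. Every window $g\in\cS(\rd)\setminus\{0\}$ gives an equivalent (quasi-)norm, and $M^p\subset L^2$ for $p\leq2$.

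\subsection{Metaplectic Wigner distributions}
A metaplectic operator $\hat T$ associated with a symplectic matrix $T$ is unitary and satisfies $\hat T\rho(z)\hat T^{-1}=\rho(Tz)$. Write $\cA\in Sp(2d,\bR)$ as $(A_{ij})_{i,j=1}^4$, with blocks of size $d\times d$, and set
\[
E_\cA=\begin{pmatrix}A_{11}&A_{13}\\A_{21}&A_{23}\end{pmatrix},\qquad
\cE_\cA=\begin{pmatrix}A_{12}&A_{14}\\A_{22}&A_{24}\end{pmatrix}.
\]
The distribution $W_\cA$ is \emph{shift-invertible} when $\det E_\cA\neq0$.

\begin{proposition}[{\cite[Corollary 4.4]{CG}}]\label{propCG}
If $W_\cA$ is shift-invertible, there is a metaplectic operator $\widehat{\delta_\cA}$ on $L^2(\rd)$ such that
\[
|W_\cA(f,g)(z)|=|\det E_\cA|^{-1/2}\,|V_{\widehat{\delta_\cA}g}f(E_\cA^{-1}z)|,\qquad f,g\in L^2(\rd).
\]
\end{proposition}

\subsection{Sumsets}
Let $X+Y=\{x+y:x\in X,\ y\in Y\}$, and let $X^{(n)}=X+\dots+X$, with $n$ summands. The following form of the Pl\"unnecke--Ruzsa inequality is deduced from the discrete one in the Appendix.

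\begin{proposition}\label{propPR}
If $X,Y\subset\rn$ are non-empty compact sets and $|Y|>0$, then
\[
|X^{(n)}|\leq|X+Y|^n/|Y|^{n-1}.
\]
\end{proposition}

\section{Nazarov's inequality in the plane}\label{sec:plane}

\begin{theorem}\label{thmPlane}
Let $n\geq2$. For all $S,\Sigma\subset\rn$ of finite measure and all $f\in L^2(\rn)$,
\[
\norm{f}_2\leq \exp\big(C_n(1+(|S||\Sigma|)^{1/2})\big)\,\eps(f;S,\Sigma).
\]
\end{theorem}

\begin{proof}
We argue by induction on $n$. In dimension $n-1$ we may use
\begin{equation}\label{linear}
\norm{u}_2\leq e^{C(1+|E||F|)}\eps(u;E,F),\qquad u\in L^2(\bR^{n-1}).
\end{equation}
For $n=2$ this is Theorem \ref{thmNaz}. For $n>2$ it follows from the inductive hypothesis, since $t^{1/2}\leq1+t$.

The case $|S||\Sigma|=0$ is trivial. Otherwise, after a dilation, we may assume that $|S|=|\Sigma|=\nu$. Write $\eps=\eps(f;S,\Sigma)$ and
\[
a(x_1)=|S_{x_1}|,\qquad b(\xi')=|\Sigma^{\xi'}|.
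\]
Both functions have integral $\nu$. For $r>0$ define
\[
\mu(r)=r\,|\{a>r\}|+r\,|\{b>r\}|,\qquad Q(r)=\norm{G}_{\{a\leq r,\ b\leq r\}}+\eps.
\]
Conditions on $a$ and $b$ in the subscript of $\norm{G}$ describe subsets of the $(x_1,\xi')$-space. We compare the values of $Q$ at different scales.

\medskip
\emph{Step 1. For every $r>0$,}
\begin{equation}\label{heavy}
Q(2r)\leq e^{C(1+\mu(r))}Q(r).
\end{equation}
If $a(x_1)\leq2r$, apply \eqref{linear} to $f(x_1,\cdot)$ with the sets $S_{x_1}$ and $\{b>r\}$. The product of their measures is at most $2\mu(r)$. Taking the $L^2$ norm over these $x_1$ gives
\[
\norm{G}_{\{a\leq2r\}}\leq e^{C(1+\mu(r))}\big(\norm{f}_{S^c}+\norm{G}_{\{b\leq r\}}\big).
\]
If $b(\xi')\leq r$, apply Theorem \ref{thmNaz} to $G(\cdot,\xi')$ with the sets $\{a>r\}$ and $\Sigma^{\xi'}$. The product of their measures is at most $\mu(r)$, so
\[
\norm{G}_{\{b\leq r\}}\leq e^{C(1+\mu(r))}\big(\norm{G}_{\{a\leq r,\ b\leq r\}}+\norm{\hat f}_{\Sigma^c}\big).
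\]
These two estimates imply \eqref{heavy}.

\medskip
\emph{Step 2. If $0<r<R$ and $\mu\leq1/16$ on $[r,R]$, then}
\begin{equation}\label{light}
Q(R)\leq5Q(r).
\end{equation}
The constant here does not depend on $R/r$. This is in the spirit of the uncertainty principle for thin sets of Shubin, Vakilian and Wolff \cite{SVW}. Partition $\{a\leq R,\ b\leq R\}$ into
\begin{align*}
\mathcal X&=\{r<b\leq R,\ a\leq b\},\\
\mathcal Y&=\{r<a\leq R,\ b<a\},\\
\mathcal Z&=\{a\leq r,\ b\leq r\},
\end{align*}
and let $X,Y,Z$ be the $L^2$ norms of $G$ on these sets.

Fix a row with $a(x_1)\leq R$, and let $F=\{\xi':b(\xi')>r,\ b(\xi')\geq a(x_1)\}$. We claim that $a(x_1)|F|\leq1/16$. If $a(x_1)\leq r$, this follows from $\mu(r)\leq1/16$. If $a(x_1)>r$, then $t|F|\leq\mu(t)\leq1/16$ for $r<t<a(x_1)$, and we let $t\uparrow a(x_1)$.

In this row, $F$ contains the section of $\mathcal X$, and $F^c$ is contained in the section of $\mathcal Y\cup\mathcal Z$. Apply Lemma \ref{lemSmall} with $E=S_{x_1}$ and take the $L^2$ norm over the rows. We obtain
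\[
X\leq\tfrac13(Y+Z)+\tfrac43\eps.
\]

Now fix a column with $b(\xi')\leq R$. Put $t=\max(r,b(\xi'))$ and $F=\{a>t\}$, so that $b(\xi')|F|\leq\mu(t)\leq1/16$. In this column, $F$ contains the section of $\mathcal Y$, and $F^c$ is contained in the section of $\mathcal X\cup\mathcal Z$. Lemma \ref{lemSmall} for the inverse transform, with $u=\hat f(\cdot,\xi')$ and $E=\Sigma^{\xi'}$, yields
\[
Y\leq\tfrac13(X+Z)+\tfrac43\eps.
\]
Adding the two inequalities, we find $X+Y\leq Z+4\eps$. Thus $Q(R)\leq2Z+5\eps$, which proves \eqref{light}.

\medskip
\emph{Step 3. Summation over the scales.} Since $\sum_{j\in\bZ,\,2^j<t}2^j\leq2t$ for $t\geq0$,
\begin{equation}\label{summu}
\sum_{j\in\bZ}\mu(2^j)\leq4\nu.
\end{equation}
Call the interval $[2^j,2^{j+1}]$ \emph{heavy} if $\mu(2^j)>1/32$, and \emph{light} otherwise. On a light interval, $\mu\leq2\mu(2^j)\leq1/16$. By \eqref{summu}, there are at most $128\nu$ heavy intervals. Hence the light intervals in $[2^{-m},2^m]$ form at most $128\nu+1$ runs of consecutive intervals.

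We apply \eqref{heavy} to each heavy interval and \eqref{light} to each run. Using \eqref{summu} again,
\[
Q(2^m)\leq e^{C(1+\nu)}Q(2^{-m}),\qquad m\geq1.
\]
As $m\to\infty$, the left-hand side tends to $\norm{f}_2+\eps$, because $a$ and $b$ are finite a.e. On the other hand,
\[
\lim_{m\to\infty}Q(2^{-m})\leq\norm{G}_{\{a=0\}}+\eps\leq\norm{f}_{S^c}+\eps\leq2\eps.
\]
The theorem follows.
\end{proof}

\begin{example}
Let $n=2$ and $f(x)=e^{-\pi|x|^2}$, and let $S=\Sigma$ be the centred disc of area $\nu$. Then $\eps(f;S,\Sigma)=2e^{-\nu}\norm{f}_2$. Hence the power $1/2$ in Theorem \ref{thmPlane} is optimal in the plane.
\end{example}

\section{Sets with small sumsets}\label{sec:sum}

For $n\geq3$, the number of scales in the preceding proof can exceed $(|S||\Sigma|)^{1/n}$. We now bound the number of relevant scales by the additive growth of $S$.

\begin{definition}
Let $S\subset\rn$ be compact. For $1\leq i\leq n$, its \textbf{$i$-th width} is
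\[
w_i(S)=\sup_{y\in\bR^{i-1}}\big|\{x_i:x\in S,\ (x_1,\dots,x_{i-1})=y\}\big|.
\]
In particular, $w_1(S)$ is the measure of the projection of $S$ onto the first axis. We put $w(S)=w_1(S)\cdots w_n(S)$.
\end{definition}

Clearly $w_i(S_{x_1})\leq w_{i+1}(S)$. This gives the first inequality below, and the second follows by induction and Fubini's theorem:
\begin{equation}\label{widths}
w_1(S)\,w(S_{x_1})\leq w(S),\qquad |S|\leq w(S).
\end{equation}

\begin{lemma}\label{lemWidth}
Every non-empty compact set $S\subset\rn$ satisfies $w(S)\leq|S^{(n)}|$.
\end{lemma}
\begin{proof}
Let $X_1,\dots,X_n\subset\rn$ be non-empty compact sets such that the first $i-1$ coordinates are constant on $X_i$. Let $\beta_i$ be the measure of the projection of $X_i$ onto the $i$-th axis. We claim that
\[
|X_1+\dots+X_n|\geq\beta_1\cdots\beta_n.
\]
This is clear for $n=1$. For $n>1$, the set $X_2+\dots+X_n$ lies in a hyperplane $x_1=\text{const}$. By induction, its $(n-1)$-dimensional measure is at least $\beta_2\cdots\beta_n$. A translate of it is contained in the section of $X_1+\dots+X_n$ at $x_1$, for all $x_1$ in a set of measure $\beta_1$. This proves the claim.

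Now take $X_i=\{x\in S:(x_1,\dots,x_{i-1})=y^{i}\}$, and pass to the supremum over $y^i\in\bR^{i-1}$.
\end{proof}

\begin{proposition}\label{propWidth}
Let $n\geq1$, let $S\subset\rn$ be compact, and let $\Sigma\subset\rn$. Suppose that $\nu>0$, $\kappa\geq1$ and an integer $L\geq1$ satisfy
\[
|S|\leq\nu,\qquad w(S)\leq2^L\nu,\qquad \nu|\Sigma|\leq\kappa^n.
\]
Then every $f\in L^2(\rn)$ that vanishes outside $S$ satisfies
\[
\norm{f}_2\leq\exp(C_nL^{n-1}\kappa)\norm{\hat f}_{\Sigma^c}.
\]
\end{proposition}
\begin{proof}
For $n=1$ this follows from Theorem \ref{thmNaz}. Let $n\geq2$, and assume the statement in dimension $n-1$. We may suppose that $|S|>0$. Put
\[
r_j=2^{L-j}\nu/w_1(S),\qquad 0\leq j\leq L.
\]
For $j<L$ let $A_j=\{x_1:|S_{x_1}|>r_j\}$, and let $A_L$ be the projection of $S$ onto the first axis. Then
\[
|A_j|\leq\nu/r_j,\qquad 0\leq j\leq L.
\]
By \eqref{widths}, $|S_{x_1}|\leq w(S_{x_1})\leq r_0$ for all $x_1$, so $A_0$ is empty. Hence the numbers $q_j=\norm{G}_{A_j^c\times\bR^{n-1}}$ satisfy $q_0=\norm{f}_2$ and $q_L=0$.

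Fix $j<L$ and set $B_j=\{\xi':|\Sigma^{\xi'}|>\kappa r_j/\nu\}$. For $x_1\notin A_j$ we have
\[
|S_{x_1}|\leq r_j,\qquad w(S_{x_1})\leq2^Lr_j,\qquad r_j|B_j|\leq\nu|\Sigma|/\kappa\leq\kappa^{n-1}.
\]
The inductive hypothesis therefore applies to $f(x_1,\cdot)$, with $S_{x_1},B_j,r_j$ in place of $S,\Sigma,\nu$. Integrating over $x_1\notin A_j$, we get
\[
q_j\leq\exp(C_{n-1}L^{n-2}\kappa)\norm{G}_{\bR\times B_j^c}.
\]
For $\xi'\notin B_j$ we have $|A_{j+1}||\Sigma^{\xi'}|\leq\kappa r_j/r_{j+1}=2\kappa$. Theorem \ref{thmNaz}, applied to these columns, gives
\[
\norm{G}_{\bR\times B_j^c}\leq e^{C\kappa}\big(q_{j+1}+\norm{\hat f}_{\Sigma^c}\big).
\]
Thus $q_j\leq\exp(CL^{n-2}\kappa)(q_{j+1}+\norm{\hat f}_{\Sigma^c})$. Iterating $L$ times proves the proposition.
\end{proof}

\begin{theorem}\label{thmSum}
Let $S\subset\rn$ be compact and non-empty, let $\nu>0$ satisfy $\nu\geq|S|$, and let $\Sigma\subset\rn$ have finite measure. Then $\norm{f}_2\leq e^{\Theta}\eps(f;S,\Sigma)$ for all $f\in L^2(\rn)$, where
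\[
\Theta=C_n\Big(\log\Big(e+\frac{|S^{(n)}|}{\nu}\Big)\Big)^{n-1}\big(1+(\nu|\Sigma|)^{1/n}\big).
\]
\end{theorem}
\begin{proof}
By Lemma \ref{lemWidth}, Proposition \ref{propWidth} applies to $1_Sf$ with
\[
L=\lceil\log_2(2+|S^{(n)}|/\nu)\rceil,\qquad \kappa=1+(\nu|\Sigma|)^{1/n}.
\]
It remains to use $\norm{f}_2\leq\norm{1_Sf}_2+\norm{f}_{S^c}$ and $\norm{\widehat{1_Sf}}_{\Sigma^c}\leq\eps(f;S,\Sigma)$.
\end{proof}

\begin{remark}
If $|S|>0$ and $|S+S|\leq K|S|$, then $|S^{(n)}|\leq K^n|S|$ by Proposition \ref{propPR}. Hence the conjectured inequality holds for such $S$ and arbitrary $\Sigma$, with an extra factor $(1+\log K)^{n-1}$ in the exponent. For convex bodies, $K=2^n$.
\end{remark}

\section{Concentration of the short-time Fourier transform}\label{sec:stft}

The following identity goes back to Jaming \cite{Jam98} and Janssen \cite{Jan}. Translated versions of it were used for Hardy-type theorems in \cite{GZ}. We include the proof to fix the normalization.

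\begin{lemma}\label{lemInv}
Let $f,g\in L^2(\rd)$, $F=A(f,g)$ and $u\in\rdd$. Then
\[
H(z)=F(u/2+z)F(u/2-z)
\]
belongs to $L^1\cap L^2$, and $\hat H(Jz)=H(z)$ for all $z\in\rdd$.
\end{lemma}
\begin{proof}
The integrability holds because $F\in L^2\cap L^\infty$. By \eqref{comm},
\[
A(\rho(-u/2)f,g)(z)=e^{-\pi i[u/2,z]}F(u/2+z).
\]
The phases at $z$ and $-z$ cancel, so it suffices to treat $u=0$. We have $F(-z)=\overline{A(g,f)(z)}$ and, by \eqref{comm} again,
\[
e^{-2\pi i[z,w]}F(z)=A(\rho(w)f,\rho(w)g)(z).
\]
Therefore \eqref{moyal} gives
\[
\hat H(-Jw)=\la A(\rho(w)f,\rho(w)g),A(g,f)\ra=\la\rho(w)f,g\ra\overline{\la\rho(w)g,f\ra}=H(w).
\]
Since $H$ is even, the assertion follows.
\end{proof}

\begin{theorem}\label{thmSTFT}
For every $d\geq1$ there is $C_d>0$ such that, for all $f,g\in L^2(\rd)$ and all $\Omega\subset\rdd$ of finite measure,
\[
\int_{\Omega^c}|V_gf(z)|^2dz\geq e^{-C_d|\Omega|^{1/d}}\norm{f}_2^2\norm{g}_2^2.
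\]
\end{theorem}

\begin{proof}
Let $n=2d$. We normalize $\norm{f}_2=\norm{g}_2=1$ and put $F=A(f,g)$, so that $\norm{F}_2=1$ and $|F|\leq1$. For $t\geq1$ define
\[
m(t)=\inf\{|\Omega|:\norm{F}_{\Omega^c}\leq e^{-t}\}.
\]
This quantity is finite. Since
\begin{equation}\label{trivial}
\norm{F}_{\Omega^c}^2\geq1-|\Omega|,
\end{equation}
we also have $m(t)\geq1/2$. We shall prove that
\begin{equation}\label{goal}
m(t)\geq c\,t^d,\qquad t\geq1.
\end{equation}
This implies $\norm{F}_{\Omega^c}\geq\exp(-\max\{1,(|\Omega|/c)^{1/d}\})$, which gives the theorem for $|\Omega|\geq1/2$. For $|\Omega|<1/2$ we use \eqref{trivial} and $1-|\Omega|\geq e^{-2|\Omega|}\geq e^{-2|\Omega|^{1/d}}$.

\medskip
\emph{Step 1. Choice of a level.} Fix $t_*\geq1$ and choose $k\in[1,t_*]$ such that
\[
\frac{m(k)}{k^d}\leq2\inf_{1\leq t\leq t_*}\frac{m(t)}{t^d}.
\]
Put $N=m(k)$. To prove \eqref{goal} at $t_*$, it suffices to show that $N\geq ck^d$. Since $N\geq1/2$, this is trivial if $k$ is bounded in terms of $d$. It is also trivial if $N>k^d$. We may therefore assume that
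\begin{equation}\label{large}
N\leq k^d,\qquad k\geq64,\qquad 48k^d\leq e^{\sqrt k/8}.
\end{equation}
The choice of $k$ also gives
\begin{equation}\label{extremal}
m(t)\geq\tfrac12N(t/k)^d,\qquad 1\leq t\leq k.
\end{equation}

Consider the compact sets $E(t)=\{|F|\geq e^{-t}\}$. Choose $\Omega_*$ with $|\Omega_*|\leq2N$ and $\norm{F}_{\Omega_*^c}\leq e^{-k}$. For $0\leq t\leq k$, Chebyshev's inequality gives $|E(t)\setminus\Omega_*|\leq1\leq 2N$. Moreover,
\[
\norm{F}_{E(t)^c}\leq|\Omega_*|^{1/2}e^{-t}+e^{-k}.
\]
Consequently,
\begin{equation}\label{upper}
|E(t)|\leq4N,\qquad \norm{F}_{E(t)^c}\leq3k^{d/2}e^{-t},\qquad 0\leq t\leq k.
\end{equation}
If $t\geq\sqrt k/4$, the last bound is at most $e^{-t/2}$ by \eqref{large}. Thus $|E(t)|\geq m(t/2)$, and \eqref{extremal} yields
\begin{equation}\label{lower}
|E(t)|\geq cN(t/k)^d,\qquad \sqrt k/4\leq t\leq k.
\end{equation}

Let $\ell=\lfloor\frac12\log_2k\rfloor\geq3$. For $j\geq1$ put
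\[
t_j=(1-2^{-j})k,\qquad s_j=2^{-j-2}k.
\]
Then $t_{j+1}=t_j+2s_j$, and $s_j\geq\sqrt k/4$ for $j\leq\ell$. For $1\leq j\leq\ell$ define
\[
U_j=E(t_j)+E(s_j),\qquad K_j=|U_j|/N,\qquad L_j=\log(e+K_j).
\]
By \eqref{lower}, $E(s_j)$ is non-empty and
\begin{equation}\label{Klower}
K_j\geq|E(t_j)|/N\geq c.
\end{equation}

\medskip
\emph{Step 2. A Fourier invariant function concentrated on a set of measure $O(N/K_j)$.} Fix $1\leq j\leq\ell$ and write $E=E(t_{j+1})$. Since
\[
\int_{\rn}|E\cap(u-E)|\,du=|E|^2\leq16N^2,
\]
there is $u\in U_j$ for which the compact set $S=(E\cap(u-E))-u/2$ satisfies
\begin{equation}\label{nuj}
|S|\leq\nu_j:=16N/K_j.
\end{equation}
Let $H$ be the function of Lemma \ref{lemInv} for this $u$. If $z\notin S$, at least one of the points $u/2\pm z$ lies outside $E$. Put $\tau=3k^{d/2}e^{-t_{j+1}}$. From \eqref{upper}, the Cauchy--Schwarz inequality and the bound $|F|\leq1$, we get
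\begin{equation}\label{tails}
\norm{H}_{L^1(S^c)}\leq2\tau,\qquad \norm{H}_{S^c}\leq2\tau.
\end{equation}
By Lemma \ref{lemInv}, $\norm{\hat H}_{(JS)^c}=\norm{H}_{S^c}$. Hence
\begin{equation}\label{epsH}
\eps(H;S,JS)\leq4\tau.
\end{equation}

Next, write $u=u_1+u_2$ with $u_1\in E(t_j)$ and $u_2\in E(s_j)$. Evaluating $H$ at $(u_1-u_2)/2$ and using \eqref{large}, we find
\begin{equation}\label{supH}
\norm{H}_\infty\geq e^{-t_j-s_j}=\frac{e^{s_j}\tau}{3k^{d/2}}\geq16k^{d/2}e^{s_j/2}\tau.
\end{equation}
In particular, $2\tau\leq\norm{H}_\infty/2$. Fourier invariance gives $\norm{H}_\infty\leq\norm{H}_1$, so \eqref{tails} implies
\[
\norm{H}_\infty\leq2\norm{H}_{L^1(S)}.
\]
This has two consequences. First, $|S|\geq1/2$, so that by \eqref{nuj}
\begin{equation}\label{Kupper}
\nu_j\geq1/2,\qquad K_j\leq32N\leq32k^d.
\end{equation}
Second, since $|S|\leq|E|\leq4k^d$, we have $\norm{H}_\infty\leq4k^{d/2}\norm{H}_2$. Together with \eqref{supH}, this gives
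\begin{equation}\label{normH}
\norm{H}_2\geq4\tau e^{s_j/2}.
\end{equation}

\medskip
\emph{Step 3. A recursion for $K_j$.} Suppose now that $j<\ell$. The set $S$ is contained in a translate of $E(t_{j+1})$. By Proposition \ref{propPR} and \eqref{lower},
\[
|S^{(n)}|\leq\frac{|U_{j+1}|^n}{|E(s_{j+1})|^{n-1}}\lesssim2^{jd(n-1)}K_{j+1}^nN.
\]
Therefore
\[
\log\big(e+|S^{(n)}|/\nu_j\big)\lesssim j+L_j+L_{j+1}.
\]
Apply Theorem \ref{thmSum} to $H$, with $\Sigma=JS$ and $\nu=\nu_j$. Here $(\nu|\Sigma|)^{1/n}\leq\nu_j^{1/d}$ and $\nu_j\geq1/2$. Comparing \eqref{epsH} with \eqref{normH}, we obtain
\[
s_j\lesssim(j+L_j+L_{j+1})^{n-1}(N/K_j)^{1/d}.
\]
Since $s_j=2^{-j-2}k$, this is equivalent to
\begin{equation}\label{rec}
K_j\,\frac{k^d}{N}\lesssim2^{jd}(j+L_j+L_{j+1})^{d(n-1)},\qquad 1\leq j<\ell.
\end{equation}

\medskip
\emph{Step 4. Solving the recursion.} Let $\lambda=\max_{1\leq j\leq\ell}L_j/j$. We claim that $\lambda\lesssim1$.

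If the maximum is attained at $j=\ell$, the claim follows from \eqref{Kupper}, because $L_\ell\lesssim\log k\lesssim\ell$. Otherwise $L_j=\lambda j$ for some $j<\ell$, and $L_{j+1}\leq2\lambda j$. We take logarithms in \eqref{rec} and use $k^d/N\geq1$:
\[
\lambda j\lesssim j+\log\big(j(1+3\lambda)\big).
\]
Dividing by $j$ gives $\lambda\lesssim1+\log(1+3\lambda)$, and the claim follows.

In particular, $L_1$ and $L_2$ are bounded in terms of $d$. Now \eqref{rec} with $j=1$, together with \eqref{Klower}, gives $k^d\lesssim N$. This proves \eqref{goal}, and hence the theorem.
\end{proof}

\section{Shift-invertibility and uncertainty}\label{sec:meta}

\begin{definition}
The \textbf{minimal loss} of $W_\cA$ at volume $\nu>0$ is
\[
\Gamma_\cA(\nu)=\inf\Big\{\int_{\Omega^c}|W_\cA(f,g)(z)|^2dz:\ \norm{f}_2=\norm{g}_2=1,\ |\Omega|\leq\nu\Big\}.
\]
\end{definition}

\begin{theorem}\label{thmWA}
Let $W_\cA$ be a metaplectic Wigner distribution and $\nu>0$.\\
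(i) If $W_\cA$ is shift-invertible and $\theta=(\nu/|\det E_\cA|)^{1/d}$, then
\[
e^{-C_d\theta}\leq\Gamma_\cA(\nu)\leq2^de^{-\theta/2}.
\]
(ii) If $W_\cA$ is not shift-invertible, then $\Gamma_\cA(\nu)=0$.
\end{theorem}

\begin{proof}
$(i)$ By Proposition \ref{propCG},
\[
\int_{\Omega^c}|W_\cA(f,g)|^2=\int_{(E_\cA^{-1}\Omega)^c}|V_{\widehat{\delta_\cA}g}f|^2.
\]
Since $\widehat{\delta_\cA}$ is unitary, the lower bound is Theorem \ref{thmSTFT}.

For the upper bound, take $f=\widehat{\delta_\cA}g=\varphi$, and let $E_\cA^{-1}\Omega$ be the centred ball of volume $\theta^d$. Its radius $R$ satisfies $\pi R^2=(d!)^{1/d}\theta\geq\theta$, and
\[
\int_{|z|>R}e^{-\pi|z|^2}dz\leq e^{-\pi R^2/2}\int_{\rdd}e^{-\pi|z|^2/2}dz=2^de^{-\pi R^2/2}.
\]

$(ii)$ For $v\in\rdd$, multiplication by $e^{2\pi iv\cdot z}$ on $L^2(\rdd)$ is the operator $\rho(0,v)$. The block formula for the inverse of a symplectic matrix gives
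\[
\hat\cA^{-1}\rho(0,v)\hat\cA=\rho(\cA^{-1}(0,v))=\rho(P_1v)\otimes\rho(P_2v),
\]
where $P_1=-JE_\cA^T$ and $P_2=-J\cE_\cA^T$. Consequently,
\begin{equation}\label{char}
\int_{\rdd}|W_\cA(f,g)(z)|^2e^{2\pi iv\cdot z}dz=\la\rho(P_1v)f,f\ra\,\la\rho(P_2v)\bar g,\bar g\ra.
\end{equation}
The map $v\mapsto(P_1v,P_2v)$ is injective, since $\cA^{-1}$ is. Moreover, $\cA^{-1}$ is symplectic and $\{0\}\times\rdd$ is isotropic, so
\[
[P_1v,P_1v']+[P_2v,P_2v']=0,\qquad v,v'\in\rdd.
\]

Suppose that $E_\cA$ is singular, and choose $v_0\neq0$ with $P_1v_0=0$. Then $w=P_2v_0$ is non-zero, and $[w,P_2v]=0$ for all $v$. Choose $T\in Sp(d,\bR)$ with $Tw=(0,e_1)$, where $e_1$ is the first basis vector of $\rd$. For every $v$, the $x_1$-coordinate of $TP_2v$ equals $[Tw,TP_2v]$, and hence vanishes.

For $0<s\leq1$, let $D_s$ be the symplectic dilation that divides $x_1$ by $s$, multiplies $\xi_1$ by $s$, and fixes the other coordinates. Put $T_s=D_sT$. The positive definite quadratic forms
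\[
q_s(v)=|P_1v|^2+|T_sP_2v|^2
\]
are uniformly bounded in $s$, and $q_s(v_0)=s^2$. Therefore $\det q_s\to0$ as $s\to0$.

Take $f=\varphi$ and $\bar g=\hat T_s^{-1}\varphi$. The right-hand side of \eqref{char} becomes $e^{-\pi q_s(v)/2}$. Thus $|W_\cA(f,g)|^2$ is a centred Gaussian probability density, whose covariance matrix $B_s$ satisfies $\det B_s\to0$. Choose $R_s$ so that the ellipsoid $\{z:z\cdot B_s^{-1}z\leq R_s^2\}$ has measure $\nu$. Then $R_s\to\infty$, and the mass outside this ellipsoid tends to zero.
\end{proof}

\begin{example}
For the $\tau$-Wigner distribution
\[
W_\tau(f,g)(x,\xi)=\int_{\rd}f(x+\tau t)\overline{g(x-(1-\tau)t)}e^{-2\pi i\xi\cdot t}dt,
\]
one has $|\det E_\cA|=|\tau(1-\tau)|^d$, cf. \cite{CG}. Hence, for $\tau\notin\{0,1\}$,
\[
\int_{\Omega^c}|W_\tau(f,g)|^2\geq\exp\Big(-\frac{C_d|\Omega|^{1/d}}{|\tau(1-\tau)|}\Big)\norm{f}_2^2\norm{g}_2^2.
\]
The value $\tau=1/2$ gives the Wigner distribution. For $\tau=0$ and $\tau=1$ the minimal loss is zero.
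\end{example}

\section{Applications to time-frequency spaces}\label{sec:appl}

Shift-invertible distributions define the spaces $M^p(\rd)$ for $0<p\leq\infty$, by \cite[Theorem 7.1]{CG}. Annihilating sets for the STFT on modulation spaces were studied in \cite{FG}. Theorem \ref{thmSTFT} bounds the cost of discarding an arbitrary set of finite measure.

\begin{theorem}
Let $W_\cA$ be shift-invertible, $g\in\cS(\rd)\setminus\{0\}$ and $0<p\leq\infty$. There is $C=C(\cA,g,p,d)$ such that
\[
\norm{f}_{M^p}\leq Ce^{C|\Omega|^{1/d}}\norm{W_\cA(f,g)}_{L^p(\Omega^c)}
\]
for all $f\in M^p(\rd)$ and all $\Omega\subset\rdd$ of finite measure.
\end{theorem}
\begin{proof}
For Schwartz windows, the representation of $W_\cA$ as a rescaled STFT extends to $f\in\cS'(\rd)$, and $\widehat{\delta_\cA}g\in\cS(\rd)$. It therefore suffices to treat $F=V_gf$ with $\norm{g}_2=1$. Put $\delta=e^{-C_d|\Omega|^{1/d}}$, $F_0=1_\Omega F$ and $F_1=F-F_0$. Since $\norm{F_0}_p\leq|\Omega|^{1/p}\norm{F}_\infty$, we only need to bound $\norm{F}_\infty$ in terms of $\norm{F_1}_p$.

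If $p\leq2$, then $f\in L^2$, and Theorem \ref{thmSTFT} gives
\[
\delta\norm{f}_2^2\leq\norm{F_1}_2^2\leq\norm{f}_2^{2-p}\norm{F_1}_p^p.
\]
Hence $\norm{F}_\infty\leq\norm{f}_2\leq\delta^{-1/p}\norm{F_1}_p$.

If $p>2$, let $P=V_gV_g^*$. Its integral kernel has modulus $|V_gg(z-w)|$, and $F=PF$ by the reproducing formula. On $L^2$, Theorem \ref{thmSTFT} gives
\[
\norm{1_\Omega P1_\Omega}=\norm{1_\Omega V_g}^2\leq1-\delta.
\]
The function $F_0$ lies in $L^2$, since $F$ is bounded, and $F_0-1_\Omega PF_0=1_\Omega PF_1$. Hence $\delta\norm{F_0}_2\leq|\Omega|^{1/2}\norm{PF_1}_\infty$. By H\"older's inequality,
\[
\norm{F}_\infty\leq\norm{F_0}_2+\norm{PF_1}_\infty\leq\big(1+\delta^{-1}|\Omega|^{1/2}\big)\norm{V_gg}_{p'}\norm{F_1}_p.\qedhere
\]
\end{proof}

Lieb \cite{Lieb} proved that $\int|V_gf|^p\geq(2/p)^d$ for normalized $f,g$ and $1\leq p\leq2$, with equality for $f=g=\varphi$. The Gaussian value $(2/p)^d$ remains of the optimal order throughout the quasi-Banach range.

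\begin{corollary}
There is $c_d>0$ such that, for every shift-invertible $W_\cA$, all $f,g\in L^2(\rd)$ and all $0<p\leq1$,
\[
\int_{\rdd}|W_\cA(f,g)(z)|^pdz\geq c_d\,p^{-d}\,|\det E_\cA|^{1-p/2}\norm{f}_2^p\norm{g}_2^p.
\]
\end{corollary}
\begin{proof}
By Proposition \ref{propCG}, it suffices to consider $F=V_gf$ with $\norm{f}_2=\norm{g}_2=1$. Let $\Omega=\{|F|\geq e^{-(C_d+1)/p}\}$. If $|\Omega|\geq p^{-d}$, then $\int|F|^p\geq e^{-C_d-1}p^{-d}$. Otherwise, since $|F|\leq1$, Theorem \ref{thmSTFT} gives
\[
\int|F|^p\geq\int_{\Omega^c}|F|\geq e^{(C_d+1)/p}\int_{\Omega^c}|F|^2\geq e^{1/p}\geq\frac{p^{-d}}{d!}.\qedhere
\]
\end{proof}

\appendix
\section{}

The Pl\"unnecke--Ruzsa inequality states that non-empty finite subsets $X,Y$ of an abelian group satisfy
\begin{equation}\label{PRdisc}
\#X^{(n)}\leq\big(\#(X+Y)\big)^n/(\#Y)^{n-1},
\end{equation}
see \cite[Chapter 6]{TV} or \cite{Pet}. We give the standard passage to compact sets.

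\begin{proof}[Proof of Proposition \ref{propPR}]
For $h>0$ let $B_h=[-nh,nh]^n$, and put
\[
X_h=h\bZ^n\cap(X+B_h),\qquad Y_h=h\bZ^n\cap(Y+B_h).
\]
Since $Y\subset Y_h+[0,h)^n$, we have $|Y|\leq h^n\#Y_h$.

Given $x^1,\dots,x^n\in X$, round their sum down, coordinatewise, to $y\in h\bZ^n$. Round $x^1,\dots,x^{n-1}$ down to $y^1,\dots,y^{n-1}$, and set $y^n=y-y^1-\dots-y^{n-1}$. Then every $y^i$ belongs to $X_h$. It follows that $X^{(n)}\subset X_h^{(n)}+[0,h)^n$, and so $|X^{(n)}|\leq h^n\#X_h^{(n)}$.

Finally, $h^n\#(X_h+Y_h)\leq|X+Y+B_{3h}|$. The right-hand side tends to $|X+Y|$ as $h\to0$, because $X+Y$ is compact. Apply \eqref{PRdisc} to $X_h$ and $Y_h$, and let $h\to0$.
\end{proof}

\end{document}
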